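# The Ising Model and the Tutte Polynomial in Minor-Closed Graph Classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The partition function of the Ising model is the Tutte polynomial along the hyperbola $(x-1)(y-1)=2$. It is #P-hard in general and computable in polynomial time on planar graphs. We determine exactly the minor-closed classes on which it is tractable. Call a graph *star-crossing* if it has a drawing in which each edge is crossed at most once and one fixed vertex is incident with exactly one edge of every crossing. The problem is polynomial on a minor-closed class that misses some star-crossing graph, and #P-hard on every other minor-closed class. This completes the complexity classification of the Tutte polynomial, at every algebraic point, on all minor-closed classes.

There are two technical contributions. The first is a decomposition theorem that allows every leaf piece to be replaced by a planar mimicking network on three terminals, although the separators may be much larger. The second is a hardness construction in which a single vertex takes part in all crossings.

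## 1 Introduction

Given a graph $G=(V,E)$ with edge weights $w$, the partition function of the zero-field Ising model is

$$Z(G,w)=\sum_{\sigma:V\to\{\pm1\}}\ \prod_{uv\in E:\ \sigma(u)\ne\sigma(v)}w(uv).$$

We write $Z(G,z)$ when all weights equal $z$. On the hyperbola $H_2:(x-1)(y-1)=2$ it determines, and is determined by, the Tutte polynomial. If $G$ has $\kappa$ components and $y\neq 0$, then

$$y^{|E|}Z(G,1/y)=2^{\kappa}(y-1)^{|V|-\kappa}\,T(G;x,y).\tag{1}$$

Jaeger, Vertigan and Welsh [9] proved that evaluating $T$ is #P-hard at every algebraic point, with the following polynomial exceptions, which we call *easy*: the hyperbola $(x-1)(y-1)=1$, and the points $\pm(1,1)$, $(0,-1)$, $(-1,0)$, $\pm(i,-i)$, $(\omega,\omega^2)$, $(\omega^2,\omega)$, where $\omega=e^{2\pi i/3}$. Vertigan [22] showed that every other point off $H_2$ remains hard on planar graphs. Andrzejak [1] and Noble [17] gave polynomial algorithms for bounded treewidth. By the grid theorem, these results settle the complexity on every minor-closed class, except on $H_2$.

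On $H_2$, planar graphs are tractable by the work of Kasteleyn and Fisher [7, 11]. So are graphs of bounded genus [8, 20]. Likhosherstov, Maximov and Chertkov [12] treated $3$-clique-sums of planar and small graphs, including $K_5$-minor-free and $K_{3,3}$-minor-free graphs. On the other hand, Barahona [2] showed that one vertex added to a planar graph, acting as a magnetic field, makes the problem hard. Meng and Pan [15] classified Boolean counting constraint problems on the classes that exclude a complete graph. To our knowledge, the boundary for general minor-closed classes has remained open.

The analogous boundary for counting perfect matchings was found by Thilikos and Wiederrecht [21], following a hardness result of Curticapean and Xia [5]. It does not transfer. The reduction from the Ising model to matchings does not preserve excluded minors, and planar graphs with one added vertex are easy for matchings.

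### 1.1 Our Contributions

Inputs may have parallel edges. A multigraph belongs to a class if its underlying simple graph does.

**Definition 1.** A graph is *star-crossing* if it has a vertex $a$ and a drawing in the plane such that each edge is crossed at most once, and exactly one of the two edges at each crossing is incident with $a$.

Our main theorem is the following.

**Theorem 2.** *Let $\mathcal G$ be a minor-closed class.*

1. *If $\mathcal G$ misses some star-crossing graph, then $Z(G,w)$ can be computed in deterministic polynomial time for $G\in\mathcal G$ and rational weights $w$.*
2. *Otherwise, computing $Z(G,z)$ for $G\in\mathcal G$ is #P-hard for every fixed algebraic $z\notin\{0,\pm1,\pm i\}$.*

**Corollary 3.** *Let $\mathcal G$ be minor-closed, and let $(x,y)$ be an algebraic point that is not easy. Evaluating $T(G;x,y)$ on $\mathcal G$ is polynomial if $(x,y)\in H_2$ and $\mathcal G$ misses a star-crossing graph, or if $(x,y)\notin H_2$ and $\mathcal G$ misses a planar graph. In all other cases it is #P-hard.*

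The tractable side contains every class of bounded genus and every class excluding a single-crossing graph. It also contains the $K_{3,t}$-minor-free graphs, for every $t$.

On all these classes we can also compute the maximum weight of a cut, for integer weights written in unary. This extends Kamiński's theorem on Max-Cut in single-crossing-minor-free graphs [10]. Our hardness proof uses cancellation, so it does not settle Max-Cut on the remaining classes.

The algorithm uses the strategy of Chauhan, Datta, Gupta and Sharma [4] for the even-path problem, which follows Chambers and Eppstein [3]. A leaf piece on at most three terminals is replaced by a small planar *mimicking network*, so that its parent piece stays tractable. For the Ising model this network is the triangle of the classical star–triangle relation, also used in [12].

The new difficulty is that our classes have no decomposition along $3$-clique-sums into tractable pieces. Our first technical contribution, Lemma 10, shows that three terminals suffice once boundedly many spins are fixed. The second, Lemma 11, adapts the idea of Curticapean and Xia [5] of correcting the signs of crossings on the outer face. Their proofs are in the appendix.

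## 2 Preliminaries

We write $N(K)$ for the set of vertices outside $K$ with a neighbour in $K$, and $N[v]=N(v)\cup\{v\}$. The graph $G/A$ is obtained by identifying the vertices of $A$, which need not be connected. For $B\subseteq V(G)$, $\mathrm{torso}(G,B)$ is obtained from $G[B]$ by making $N(K)$ a clique for every component $K$ of $G-B$.

*Genus* means Euler genus. We use these standard facts [16]:

- Genus does not increase under taking minors, or under replacing a vertex of degree three by a triangle on its neighbours.
- Identifying two vertices increases it by at most two.
- It is additive over blocks.
- Graphs of bounded genus have bounded chromatic number and can be embedded in polynomial time.

**Theorem 4** ([8, 20], with the reduction of [7]). *On graphs of bounded genus, $Z(G,w)$ is computable in polynomial time for rational $w$.*

The *shallow vortex grid* $\mathscr S_t$ is the cylindrical grid with $t$ rows, each a cycle of length $4t$, together with extra edges in its first row. These join columns $4j-3$ and $4j-1$, and columns $4j-2$ and $4j$, for $j=1,\dots,t$.

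**Theorem 5** (Thilikos–Wiederrecht [21]). *For every minor $F$ of a shallow vortex grid there are $\alpha,\gamma$ with the following property. Every $F$-minor-free graph has a tree decomposition of adhesion at most $4\alpha$ in which every torso has genus at most $\gamma$ after deleting at most $\alpha$ vertices. The decomposition can be found in polynomial time.*

Let $J_k$ be the grid with $k$ rows and $3k$ columns, with two additions. For $j=1,\dots,k$, a *jump* edge joins the top vertices of columns $3j-2$ and $3j$. A new vertex, the *apex*, is adjacent to the top vertices of all columns $3j-1$.

**Lemma 6.** *The graph $J_k$ is star-crossing and is a minor of $\mathscr S_{2k+2}$. Every star-crossing graph is a minor of some $J_k$.*

The proof is in Appendix A.1. Note that $K_{3,k}$ is a minor of $J_k$ for $k\ge2$. One side consists of the neighbours of the apex. The other consists of the apex, the rest of the top row, and the lower rows.

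## 3 Overview and Technical Ingredients

The algorithm has two phases. The first builds a tree of pieces. The second works from the leaves to the root, replacing each processed subtree by a mimicking network and applying Theorem 4 to its parent.

**Why fixed vertices are identified.** We can afford to try all spins on a bounded set $A$. But $A$ cannot then be deleted, since it still acts on its neighbours. It behaves like a single vertex, which we call the *ground*. We therefore need each piece to have bounded genus with the ground included, and each leaf to have at most three terminals counting the ground. Theorem 5 provides neither property.

### 3.1 Spin-Mimicking Networks

**Definition 7.** A function $f$ of the spins on a set of terminals is *even* if $f(-\sigma)=f(\sigma)$. A weighted graph on these terminals is a *spin-mimicking network* for $f$ if $f(\sigma)$ is a constant multiple of the product of the weights of the edges whose ends have different spins.

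**Lemma 8.** *Every positive even function on at most three terminals has a spin-mimicking network with positive weights.*

*Proof.* With three terminals, let $f_0$ be the value when all spins agree. Let $f_p$ be the value when terminal $p$ differs from the other two. For $\{p,q,r\}=\{1,2,3\}$ put

$$w_{pq}=\sqrt{f_pf_q/(f_0f_r)}.$$

Then $f_0w_{pq}w_{pr}=f_p$, as required. Two terminals need one edge, and fewer need none. ∎

### 3.2 Pieces of Bounded Genus

**Definition 9.** A pair $A\subseteq B\subseteq V(G)$ is a *$c$-piece* of $G$ if:

- $|A|\le c$;
- every component of $G-B$ has at most three neighbours in $G/A$;
- $\mathrm{torso}(G,B)/A$ has genus at most $c$.

A set $S$ is *$\theta$-linked* if, for every $X$ with $|X|\le\theta$, some component of $G-X$ contains more than half of $S$.

**Lemma 10.** *For every $k$ there are $c,\theta$ with the following property. Given a $J_k$-minor-free graph $G$ and a $\theta$-linked set $S$, we can find in polynomial time a $c$-piece $(A,B)$ such that each component of $G-B$ contains at most half of $S$.*

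*Idea of the proof.* Theorem 5 gives a graph on a surface and a bounded set of further vertices. Colour red the places where these vertices attach. Suppose many red places have disjoint surroundings and are each joined to a large grid by three disjoint paths. Then we obtain $J_k$. Otherwise, after fixing boundedly many more vertices, each red place is on one of a few faces or is cut off by two vertices. The ground reaches the former through a few handles, and the latter become leaves with three terminals. The full proof is in Appendix A.2.

### 3.3 Crossings at a Single Vertex

Let $\mathcal E_G(t)=\sum_F t^{|F|}$, where $F$ ranges over the edge sets in which every vertex has even degree.

**Lemma 11.** *Given a connected bridgeless graph $G$, we can construct in polynomial time a star-crossing multigraph $G'$, with edge weights $t$ and $i$, and an integer $q$ such that the partition function of $G'$ is $2^{q+1}\mathcal E_G(t)$.*

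*Idea of the proof.* Draw $G$ with crossings and put a spin in each face. A planar gadget simulates each crossing up to a sign. All signs can be corrected by edges at the spin of the outer face. The full proof is in Appendix A.3.

## 4 Main Algorithm

Suppose $\mathcal G$ misses a star-crossing graph. By Lemma 6, its members are $J_k$-minor-free for some fixed $k$.

We may assume that $G$ is connected and simple. We may also assume that the weights are positive: $Z(G,w+\lambda)$ is a polynomial in $\lambda$ of degree at most $|E|$, so it can be interpolated from large values of $\lambda$.

### 4.1 Phase I

Take $c,\theta$ from Lemma 10 and put $s=2\max(\theta,c+3)+2$. A call receives a connected set $C$ with $|N(C)|<s$. The first call has $C=V$. Let $G_C=G[C\cup N(C)]$.

1. If $G_C$ has at most $s$ vertices, put $A_C=B_C=V(G_C)$ and stop. Otherwise extend $N(C)$ to a set $S\subseteq V(G_C)$ of size $s$.
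2. If $S$ is not $\theta$-linked in $G_C$, find a set $X$ witnessing this by exhaustive search, and put $A_C=B_C=S\cup X$.
3. If it is, take $(A,B)$ from Lemma 10 and put $B_C=B\cup S$. Let $A_C$ consist of $A$, $S$, and the neighbours of the components of $G_C-B$ that meet $S$.
4. Make a call for each component of $G_C-B_C$. These are the *children* of $C$.

**Lemma 12.** *All calls are valid, and there are at most $|V|$ of them. For a constant $c'$, each $(A_C,B_C)$ is a $c'$-piece of $G_C$ with $N(C)\subseteq A_C$.*

*Proof.* A child has at most $s/2+\theta<s$ neighbours after step 2, and at most $s/2+c+3<s$ after step 3. Each call places a vertex of $C$ in $B_C$, and the children are disjoint subsets of the rest of $C$. This bounds the number of calls.

The piece property is immediate in steps 1 and 2. In step 3, at most $4s$ vertices are added to $A$. A child inside a component of $G_C-B$ that meets $S$ has all its neighbours in $A_C$. Every other child is itself a component of $G_C-B$, and further identifications do not increase its number of neighbours. Finally, the additional identifications increase the genus by at most $8s$. ∎

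### 4.2 Phase II

For spins $\sigma$ on $N(C)$, let $f_C(\sigma)$ be the sum, over all spins on $C$, of the product of the weights of the disagreeing edges with an end in $C$. This function is positive and even, and $f_V=Z(G,w)$. We compute it from the functions of the children as follows.

1. Try every spin assignment $\pi$ on $A_C$. Identify $A_C$ to a ground vertex with spin $\sigma_0$, and read the spin of $a\in A_C$ as $\pi(a)\sigma_0$.
2. Each child contributes one factor, and so does each edge inside $B_C$ with an end in $C$. Each factor is now a positive even function on at most three pairwise adjacent vertices of $\mathrm{torso}(G_C,B_C)/A_C$. Replace it by its network from Lemma 8.
3. The resulting weighted graph has genus at most $c'$. Compute its partition function by Theorem 4, restore the constant factors, and divide by two to impose $\sigma_0=1$.
4. Add the results over all $\pi$ extending $\sigma$.

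The square roots in Lemma 8 can be approximated. Let $Q$ be the product of the denominators of the input weights. Then $Qf_C(\sigma)$ is an integer with polynomially many bits. The quantity we evaluate is a polynomial with nonnegative coefficients, and of polynomial degree, in the network weights. So polynomially many bits of relative precision allow us to round to the exact value. This proves Theorem 2(1).

For Max-Cut with weights $c_e$, use $w(e)=z^{c_e}$ with $z=2^{|V|+1}$. If $\mu$ is the maximum cut weight, then $z^\mu\le Z(G,w)<z^{\mu+1}$, which determines $\mu$.

### 4.3 Completing the Classification

*Proof of Theorem 2(2).* The identity

$$Z(G,z)=2^{|V|}\Big(\frac{1+z}{2}\Big)^{|E|}\mathcal E_G\Big(\frac{1-z}{1+z}\Big)$$

and [9] show that computing the polynomial $\mathcal E_G$ is #P-hard. Bridges can be deleted and components treated separately. By Lemma 11, it therefore suffices to compute the partition function of $G'$ as a polynomial in its two edge weights. We interpolate it in the standard way [9].

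If $z$ is not a root of unity, replace an edge by $\ell$ parallel edges. This simulates the distinct weights $z^\ell$.

Otherwise, $\tau=(1-z)/(1+z)$ is nonzero and purely imaginary, and $|\tau|\ne1$ because $z\ne\pm i$. Replace an edge by a path of length $\ell$. Up to a known nonzero factor, this simulates the distinct weights $(1-\tau^\ell)/(1+\tau^\ell)$.

We choose $\ell$ independently for the two classes of edges. Parallel edges do not change the underlying simple graph. Subdivision preserves the star-crossing property if the new vertices on an edge at $a$ are placed beyond its crossing. So all queries lie in $\mathcal G$. ∎

Corollary 3 follows on $H_2$ from (1) and Theorem 2, and off $H_2$ from [1, 17, 22] and the grid theorem.

## A Appendix

### A.1 Proof of Lemma 6

Draw the jumps above the grid and the apex above the jumps. Each edge at the apex crosses one jump, so $J_k$ is star-crossing.

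In $\mathscr S_{2k+2}$, take $k$ consecutive blocks of eight columns. In (row, column) coordinates, each block contains the disjoint paths

$$(1,1),(1,3),(2,3),(2,4),(2,5),(2,6),(1,6),(1,8),$$

$$(3,2),(2,2),(1,2),(1,4),(1,5),(1,7),(2,7),(3,7).$$

Join the paths of the first kind along row 1 and contract them to form the apex. The paths of the second kind give the jumps. Rows $3,\dots,k+2$, with columns $2,4,7$ of each block, give the grid.

Finally, take a star-crossing drawing on the sphere. Choose a thin disc containing $a$ and an initial part of each edge at $a$, extending just past its crossing if it has one. The boundary of the disc meets the drawing in three consecutive points for each crossing, and in one point for each uncrossed edge at $a$. Make these points vertices, and add an isolated vertex on each side of every single point.

Outside the disc we have a plane graph with $3d$ vertices on the boundary, where $d$ is the degree of $a$. Trace it along a fine grid with these vertices on the top side, and use further rows to lead them to the first $3d$ columns. The jumps and the apex of a large $J_k$ supply the part inside the disc. ∎

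### A.2 Proof of Lemma 10

All constants depend only on $k$. We choose $\theta$ last, larger than the size of every set deleted below. A set is *small* if it contains at most half of $S$. For $|X|\le\theta$, let $\mathrm{big}(X)$ be the component of $G-X$ that is not small. It shrinks as $X$ grows.

For $U\subseteq V(Q)$, the *skeleton* $\mathrm{sk}(Q,U)$ is obtained by contracting each component of $Q-U$ to a vertex, keeping only one new vertex with any given neighbourhood. We use four known results.

- **(R1) Two paths** [18, 19]. Let $v_1,\dots,v_4$ be distinct vertices of $Q$. Either there are disjoint $v_1$–$v_3$ and $v_2$–$v_4$ paths, or there is $U\supseteq\{v_1,\dots,v_4\}$ such that each component of $Q-U$ has at most three neighbours and $\mathrm{sk}(Q,U)$ can be drawn in a disc with $v_1,\dots,v_4$ on the boundary in this order. One outcome can be found in polynomial time.
- **(R2) Rooted triangles** [23]. A graph has a triangle minor rooted at $x,y,z$ unless, for some vertex $v$, each component left by deleting $v$ contains at most one of $x,y,z$.
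- **(R3) Rooted grids** [14]. For $p\le n$, let a graph have a tangle of sufficiently large order. Let $W$ be a set of $p$ vertices not contained in the small side of any separation of order less than $p$. Then there is a model of the $n\times n$ grid in which each of the first $p$ branch sets of the top row contains a vertex of $W$.
- **(R4) Weak reachability** [24]. For every $\gamma$ there is $d$ such that each graph of genus at most $\gamma$ has a vertex order with $|R(v)|\le d$ for all $v$. Here $R(v)$ is the set of vertices $u$ that are the least vertex on some $v$–$u$ path of length at most four.

#### Step 1: A frame

A *frame* is a pair of disjoint sets $(A_0,B_0)$ such that every component of $G-A_0-B_0$ is small. We call these components *outer*, and put $H=\mathrm{torso}(G-A_0,B_0)$.

For a bounded set $X\subseteq B_0$, the set $\mathrm{big}(A_0\cup X)$ must meet $B_0$. Its trace on $B_0$ is a component of $H-X$, denoted $\beta(X)$.

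For $Z\subseteq B_0$, consider the components of $H-Z-Y$ other than $\beta(Z\cup Y)$, over all $Y$ with $|Y|\le2$. The maximal ones are the *$Z$-lumps*.

Distinct $Z$-lumps $K,K'$ are disjoint and nonadjacent. Otherwise each contains a neighbour of the other, so $K\cup K'$ is connected and has at most two neighbours outside $Z$. It also avoids $\beta(Z\cup N(K)\cup N(K'))$, which contradicts maximality.

If an outer component has exactly three neighbours in $B_0$, they form a *triple*. Its *cell* consists of the triple, all outer components with this neighbourhood in $B_0$, and the edges of $G-A_0$ with an end in these components. The triple is *red* if one of these components has a neighbour in $A_0$.

A vertex of $B_0$ is *red* if it has a neighbour in $A_0$, or is adjacent to an outer component that has a neighbour in $A_0$ and at most two neighbours in $B_0$.

Take $\alpha,\gamma$ from Theorem 5 for $F=J_k$, as Lemma 6 permits.

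**Claim 1.** *We can find a frame in which $|A_0|\le\alpha+3\gamma$, the graph $H$ has genus at most $\gamma$, every outer component has at most three neighbours in $B_0$, and the following hold.*

- **(F1)** *Each cell has a triangle minor rooted at its triple.*
- **(F2)** *For a red triple $x,y,z$, in any order, the cell contains two disjoint paths: one from $x$ to $y$, and one from $z$ to a vertex outside the triple that has a neighbour in $A_0$.*
- **(F3)** *There is no $\emptyset$-lump. In particular, $H$ is connected.*

*Proof.* Orient each edge of the tree from Theorem 5 toward the big component of its adhesion set, and take a sink. Let $A_0$ be the deleted set of this node and $B_0$ the rest of its bag. This is a frame with $H$ of genus at most $\gamma$.

Restrict $B_0$ to $\mathrm{big}(A_0)$ and embed $H$. Suppose some triangle $X$ bounds no disc whose interior avoids $\beta(X)$. Move $X$ to $A_0$ and restrict $B_0$ to $\beta(X)$. Either the triangle was noncontractible, or the surface was not the sphere and the new $H$ lies in a disc. In both cases the genus drops, so this happens at most $\gamma$ times.

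Now choose such a disc for every triangle. Two triangles meet in at most an edge, so they do not cross. Their discs cannot cover the surface, since $\beta$ of their union lies outside both. The discs are therefore nested or have disjoint interiors.

Remove from $B_0$ all vertices inside the maximal discs. Each newly formed outer component is small and attaches within one triangle. Every triangle of the remaining drawing bounds a face. A $K_4$ would thus fill the whole surface, giving $|B_0|=4$. Then $\mathrm{big}(A_0\cup B_0)$ would be an outer component, which is impossible. So outer components have at most three neighbours in $B_0$, and $\mathrm{sk}(G-A_0,B_0)$ has genus at most $\gamma$.

We enlarge $B_0$, preserving these properties, until (F1) and (F2) hold.

If (F1) fails, (R2) gives a vertex $v$ of the cell. It is not in the triple, since an outer component connects any two vertices of the triple. Add $v$ to $B_0$. It takes the place of the cell's vertex in the skeleton, and each new outer component has at most two neighbours in $B_0$.

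If (F2) fails, add to the cell a vertex $g$ adjacent to all vertices outside the triple that have a neighbour in $A_0$. Apply (R1) to $(x,g,y,z)$, and add $U-g$ to $B_0$. This strictly enlarges $B_0$, since some outer component was adjacent to all of $x,g,y,z$. The disc drawing, with $g$ deleted, replaces the cell's vertex in the embedded skeleton.

When this process ends, $H$ has genus at most $\gamma$, because it arises from the skeleton by taking minors and replacing degree-three vertices by triangles.

Finally, remove all $\emptyset$-lumps from $B_0$. Each becomes part of a small outer component with at most two neighbours in $B_0$. The new $H$ is a minor of the old one, and each cell is unchanged or absorbed. A lump of the new graph, together with the adjacent old lumps, would lie in an old lump. So (F3) holds. ∎

By (F1), $H$ is a minor of $G-A_0$ with each vertex of $B_0$ in its own branch set.

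Fix a cellular embedding of $H$. Let $\widehat H$ be obtained by placing a new vertex in each face, adjacent to all vertices on that face. For $v\in B_0$, let $\Phi(v)$ be the set of other vertices sharing a face with $v$.

#### Step 2: Ranks

For a bounded set $I\subseteq B_0$, the function $X\mapsto\beta(I\cup X)$ defines a tangle of large order in $H-I$. The *rank* of $U$ in $H-I$ is the least size of a set $X$ with $U\cap\beta(I\cup X)=\emptyset$, truncated at a large constant. This is the rank function of a matroid [18]. We call its independent sets *free*. They are exactly the sets to which (R3) applies.

The next claim uses the branching argument for important separators [13].

**Claim 2.** *Let $W$ be free in $H-I$. There is a set $Z\supseteq I$, of size bounded in terms of $|I|$ and $|W|$, such that:*

1. *every $U$ with $\mathrm{rank}(W\cup U)\le|W|+2$ avoids $\beta(Z\cup Y)$ for some $Y$ with $|Y|\le2$;*
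2. *for every $v\in\beta(Z)$, the set $W$ is free in $H-I-v$.*

*Proof.* Work in $H-I$, and omit $I$ from the notation. Among the sets $\beta(X)$ that avoid $U$ and have $|X|=\mathrm{rank}(U)$, there is one, $C(U)$, contained in all the others. Moreover, $C(U')\subseteq C(U)$ for $U\subseteq U'$. Both facts follow from the submodularity of $C\mapsto|N(C)|$.

We prove the following by induction on $e\ge0$. For $U_0$ of rank $\lambda$, there is a bounded set $Z\supseteq N(C(U_0))$ such that every $U$ with $\mathrm{rank}(U_0\cup U)\le\lambda+e$ avoids $\beta(Z\cup Y)$ for some $Y$ with $|Y|\le e$.

Let $X=N(C(U_0))$. For $v\in X$, the set $U_v=U_0\cup N[v]$ has rank greater than $\lambda$, because $v$ has a neighbour in $C(U_0)$. Let $Z$ consist of $X$ and the sets supplied by induction, with $e-1$, for those $U_v$ of rank at most $\lambda+e$. There are no such $U_v$ when $e=0$.

Given $U$, put $C'=C(U_0\cup U)$. If $X\subseteq N(C')$, take $Y=N(C')\setminus X$. Otherwise choose $v\in X\setminus N(C')$. Since $C'\subseteq C(U_0)$, the set $N[v]$ avoids $C'$. Hence

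$$\mathrm{rank}(U_v\cup U)\le\lambda+e\le\mathrm{rank}(U_v)+e-1,$$

and induction applies. Taking $U_0=W$ and $e=2$ proves part 1.

If part 2 failed, $v$ would belong to a minimum set $X$ for $W$. But then $v\in\beta(Z)\subseteq C(W)\subseteq\beta(X)$, a contradiction. ∎

#### Step 3: Finding the excluded minor

**Claim 3.** *There is a constant $M$ for which neither of the following exists.*

- **(a)** *A family of $M$ disjoint red triples whose union is free in $H$.*
- **(b)** *A bounded set $I$ containing $M$ red vertices $v$ such that the sets $\Phi(v)\cup\{v\}$ are disjoint, together with three neighbours of each, such that these $3M$ neighbours are distinct and free in $H-I$.*

*Proof.* Call the $M$ triples or vertices *sites*, and call the $3M$ free vertices *roots*. By (R3), for $n$ large compared with $M$, there is an $n\times n$ grid model in $H$ or $H-I$, with one root at the top of each of the first $3M$ columns. Discard the sites using columns 1 or 2. The roots of a site lie in columns $\ell<m<r$.

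We will choose a *band* of $k$ consecutive rows below the first, restricted to columns $3,\dots,n-2$. The *leg* $L_j$ is the union of the branch sets of column $j$ above the band. We will retain many sites, each providing either of the following, as we choose:

1. disjoint paths from $L_\ell$ to $L_r$ and from $L_m$ to $A_0$;
2. a path from $L_r$ to $A_0$.

The paths will be internally disjoint from the band and from all retained legs. Paths of different sites will be disjoint outside $A_0$. They will lie in a minor of $G$ that contains the band and the legs.

*Case (a).* Start the band in row 2. Contract the other outer components to realize the edges of $H$, and use (F2) in the selected cells. The edges within a selected triple are not needed, since they join different top-row branch sets.

*Case (b).* Realize $H$ as a minor so that each site is adjacent to $A_0$. If a site is red because of an outer component, contract that component into the site. This is consistent because sites are nonadjacent. The paths to $A_0$ now pass through the site itself. It remains to find a path from $L_\ell$ to $L_r$, which we seek inside $\Phi(v)$.

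First we choose the band. Take $\gamma+1$ disjoint blocks of $k+2$ consecutive rows below row 1. Suppose that in each block some $\Phi(v)$ meets one of the $k$ inner rows, in a column from $3$ to $n-2$. In $\widehat H$, contract to one vertex $u$ the top row, the first and last columns, the sites, and the faces at the sites.

Each block then gives a $K_5$ minor containing $u$. Its other branch sets are the grid vertex that was met and three arcs of the cycle surrounding it, joined to $u$ along the rows. These minors share only $u$, so the genus exceeds $\gamma$. This is impossible. Hence some block supplies a band that avoids every $\Phi(v)$.

Next, say that two sites $v,v'$ *conflict* if $\Phi(v)$ meets a leg of $v'$, or conversely. Contracting each site with its faces and its three legs shows that the conflict graph is a minor of $\widehat H$. Its chromatic number is bounded. Retain a constant fraction of the sites, with no conflicts.

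At a site $v$, consider the sector between the edges to its roots in $L_\ell$ and $L_r$ that does not contain the edge to $L_m$. Call $v$ *twisted* if a face with a corner in this sector is incident with $L_m$, or has another corner at $v$ outside the sector.

Let $C_v$ be a cycle through $v$, $L_\ell$, the first row of the band, and $L_r$. If $v$ is twisted, there is a closed curve $\Gamma_v$, lying in $v$, that face, and possibly $L_m$ with its edge to $v$, which crosses $C_v$ exactly once. It is disjoint from $C_{v'}$ for $v'\ne v$. These curves are therefore independent in homology modulo two. So at most $\gamma$ sites are twisted, and we discard them.

For a remaining site, list the edges of the sector as $e_0,\dots,e_p$, including its two bounding edges. Cut the boundary walks of the faces in the sector at $v$. Each resulting walk begins and ends with a listed edge. The edges $e_0,e_p$ occur once as such an end, and every other listed edge occurs twice.

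Some of these walks therefore chain together from $e_0$ to $e_p$. Omitting $v$ gives a walk from $L_\ell$ to $L_r$ inside $\Phi(v)$ that avoids $L_m$. It contains the required path.

*Assembling $J_k$.* Put $k'=k\max(1,|A_0|)$. Choose $M$ so that at least $k'((3k')^2+1)$ sites remain.

If $k'$ of their intervals $[\ell,r]$ are pairwise disjoint, option 1 gives $k'$ jumps in sequence over the band. Each passes over a column joined to $A_0$.

Otherwise, more than $(3k')^2$ intervals contain a common column $p$. Discard the site with $r=p$, if there is one. By the Erdős–Szekeres theorem, there are $3k'$ sites whose right columns increase and whose left columns are monotone. Split them into consecutive groups of three.

In each group, use option 1 at the first and third sites, and join their left legs along the first row of the band. This gives a jump between their right columns. Use option 2 at the middle site. Monotonicity makes the jumps disjoint, and they avoid the part of the band to the right of $p$, apart from their ends. We again have $k'$ jumps, each over a column joined to $A_0$.

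In both cases, $k$ of these columns are joined to the same vertex of $A_0$. Contracting the unused columns gives $J_k$, a contradiction. ∎

#### Step 4: Covering the red places

**Claim 4.** *There are a bounded set $Z\subseteq B_0$ and a bounded set $\mathcal F$ of faces such that:*

- *every red triple meets $Z$ or a $Z$-lump;*
- *every red vertex lies in $Z$, in a $Z$-lump, on a face of $\mathcal F$, or on a face with a vertex of $Z$.*

*Proof.* These properties persist when $Z$ is enlarged, so we treat triples and vertices separately.

Choose a maximal family of disjoint red triples with free union $W$. By Claim 3 it has fewer than $M$ members. Every red triple $\tau$ has $\mathrm{rank}(W\cup\tau)\le|W|+2$. By Claim 2, $\tau$ avoids $\beta(Z\cup Y)$ for some $Y$ with $|Y|\le2$. A vertex of $\tau\setminus Y$ lies in $Z$ or in a $Z$-lump.

For vertices we combine this with Dvořák's greedy argument [6]. Apply (R4) to the vertex–face incidence graph of $H$, and measure distances in that graph. Maintain a set $I$ of red vertices and a set $W$, free in $H-I$, consisting of three neighbours of each member of $I$. Both are initially empty. Put $D=\bigcup_{v\in I}R(v)$, and let $Z$ be given by Claim 2.

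Suppose a red vertex $v\in\beta(Z)$ has distance more than two from $D$, and that $\mathrm{rank}(W\cup N[v])\ge|W|+3$ in $H-I$. By Claim 2, $W$ remains free after deleting $v$. The set $W\cup N(v)$ still has rank at least $|W|+3$, because a set separating it in $H-I-v$ separates $W\cup N[v]$ in $H-I$. So we can add $v$ to $I$ and extend $W$ by three of its neighbours. Repeat while possible.

Each chosen $v$ has at most $d$ earlier members $v'$ within distance four. Indeed, the least vertex $u$ of a shortest path between them lies in $R(v)\cap R(v')$. Its distance from $v$ exceeds two, so its distance from $v'$ is at most two. For a given $u$, only one chosen $v'$ can have $u\in R(v')$ and distance at most two from $u$, because a later such vertex would have been rejected.

If the process took $(d+1)M$ steps, some $M$ chosen vertices would therefore have pairwise distance greater than four. This contradicts Claim 3(b), so it stops earlier.

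At termination, consider a red vertex $v$. If $v\notin\beta(Z)$, it lies in $Z$ or in a $Z$-lump. If it fails the rank condition, then $N[v]$ avoids some $\beta(Z\cup Y)$ with $|Y|\le2$. We may omit $v$ from $Y$, and the same conclusion follows. Every other red vertex is within distance two of $D$. Add the vertices of $D$ to $Z$, and let $\mathcal F$ be the faces in $D$. ∎

Since $Z$ and $\mathcal F$ are bounded, they can be found by exhaustive search.

#### Step 5: The piece

Put $A=A_0\cup Z$. Let $B$ consist of $A_0$ and the vertices of $B_0$ outside the $Z$-lumps. There are two kinds of components of $G-B$.

- A lump together with its adjacent outer components. It is small and has at most two neighbours outside $A$.
- An outer component adjacent to no lump. It is small and has at most three neighbours in $B_0$. If it has three, and also has a neighbour in $A_0$, then its triple meets $Z$ by Claim 4.

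In either case the component has at most three neighbours in $G/A$.

To bound the genus, start from $\widehat H$. Keep the vertices of the faces in $\mathcal F$. Contract every other face vertex into an incident vertex of $Z$ if there is one, and delete it otherwise. Let $Z^+$ consist of $Z$ and the retained face vertices. Every red vertex outside $Z$ and the lumps is now adjacent to $Z^+$.

By (F3), each lump has a neighbour in $Z$. Contract the lump to a vertex, keeping its edges to one such neighbour and to its at most two neighbours in $B_0\setminus Z$. Replace this vertex by a clique on those neighbours. The genus is still at most $\gamma$. Finally identify $Z^+$, giving genus at most $\gamma+2|Z^+|$.

The resulting graph contains $\mathrm{torso}(G,B)/A$, apart from a possibly isolated ground. An edge not at the ground is an edge of $H$ or joins the two neighbours of a lump. A neighbour of the ground is red, is adjacent to $Z$ in $H$, or is adjacent to a lump. All these edges are present. Hence $(A,B)$ is the required piece. ∎

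### A.3 Proof of Lemma 11

Draw the vertices of $G$ inside a circle. Reserve a short arc of the circle for each pair of edges. Route both edges through that arc so that they cross outside the circle, at a point on the outer face. Polygonal curves in general position give such a drawing with polynomially many crossings. Let $q$ be their number, counting self-crossings.

Regard the crossings as vertices, and call the resulting edges *segments*. This plane graph is connected and bridgeless. Give $G'$ one vertex for each face, and let $a$ be the vertex of the outer face. Assignments of spins to the faces correspond two-to-one to even subgraphs of the plane graph: take the segments whose two sides have different spins.

At each crossing, add a vertex joined to the four surrounding faces by edges of weight $i$. If $p$ of these four spins are negative, summing over the new spin gives

$$i^p+i^{4-p}=\begin{cases}2&p=0,4,\\-2&p=2,\\0&p=1,3.\end{cases}$$

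This is nonzero exactly when opposite segments at the crossing are both present or both absent. The surviving assignments therefore correspond two-to-one to the even edge sets $F$ of $G$. Let $x_e$ indicate that $e\in F$. A crossing of $e$ and $f$ contributes

$$2(-1)^{x_e+x_f+x_ex_f}.$$

For each pair of distinct edges $e,f$ that cross an odd number of times, use their reserved crossing on the outer face. Join $a$ to the opposite face at that crossing by an edge of weight $i$, omitting it if it is a loop. These two faces have different spins exactly when $x_e\ne x_f$. So this edge contributes

$$i^{x_e+x_f}(-1)^{x_ex_f}.$$

Every term $(-1)^{x_ex_f}$ with $e\ne f$ now occurs an even number of times, and $x_e^2=x_e$. Thus the total contribution is $2^q\prod_e i^{n_ex_e}$, for integers $n_e$ that we can compute.

For each edge $e$, choose one of its segments. Join the two faces beside it by one edge of weight $t$ and by $(-n_e\bmod4)$ edges of weight $i$. The contribution of $F$ becomes $2^qt^{|F|}$, so the partition function is $2^{q+1}\mathcal E_G(t)$.

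All edges of $G'$ other than the sign-correcting edges at $a$ can be drawn without crossings. A sign-correcting edge passes around the vertex added at its reserved crossing, and crosses one edge from that vertex to a face next to the outer face. That face is not $a$, since the plane graph is bridgeless. Different correcting edges use different reserved crossings. Hence $G'$ is star-crossing. ∎
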